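\documentclass[reqno,12pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem*{notation}{Notation}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\Av}{\mathbf{E}}
\newcommand{\g}{\mathfrak{g}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Sel}{Sel}

\begin{document}

\title{Most bicubic Calabi--Yau threefolds have a rational point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study rational points on random fibrations in plane cubics over projective space. We prove that $100\%$ of those satisfying an explicit local condition have a rational point. We deduce that rational points are Zariski dense on more than $99\%$ of the Calabi--Yau threefolds of bidegree $(3,3)$ in $\PP^2\times\PP^2$.
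\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Random fibrations in plane cubics}

Let $n\geq 2$ and $d\geq 1$. Let $W$ be the space of forms $F(t;x,y,z)$ of degree $d$ in $t=(t_0,\dots,t_n)$ and of degree $3$ in $(x,y,z)$. A form $F\in W(\Z)$ defines a hypersurface
\[
X_F\subset \PP^n\times\PP^2,
\]
and the fibres of the projection $\pi:X_F\to\PP^n$ are plane cubics. For general $F$ this fibration has no rational section, and $X_F$ is smooth with canonical bundle $\mathcal O(d-n-1,0)$. Thus $X_F$ is Calabi--Yau if $d=n+1$ and has Kodaira dimension $n$ if $d>n+1$. We ask how often $X_F$ has a rational point. Writing $|F|$ for the largest absolute value of a coefficient, we define the \emph{density} of $\mathcal W\subset W(\Z)$ to be
\[
\lim_{H\to\infty}\frac{\#\{F\in\mathcal W:|F|\leq H\}}{\#\{F\in W(\Z):|F|\leq H\}},
\]
and we define upper and lower densities similarly.

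For hypersurfaces in a single projective space this question was raised by Poonen and Voloch \cite{PV}. They conjectured that almost all Fano hypersurfaces satisfy the Hasse principle. This is now a theorem of Browning, Le Boudec and Sawin \cite{BLS} and, for cubic surfaces, of Browning and Zanoli \cite{BZ}. Frei and Sofos \cite{FS} have proved an analogue for conic bundle surfaces. In the Calabi--Yau case Poonen and Voloch made no conjecture. Fisher, Ho and Park \cite{FHP}, who took up the question for products of projective spaces, also single out this case as the least understood.

The methods of \cite{BLS,BZ} produce points of height polynomial in $|F|$, and a typical Calabi--Yau hypersurface is not expected to have any. The method of Colliot-Th\'el\`ene, Skorobogatov and Swinnerton-Dyer for genus one fibrations (see \cite{CSS}, and \cite{CS} for recent progress) needs extra structure on the Jacobian fibration, which a general $X_F$ lacks. The closest result to ours is Bhargava's theorem \cite{Bha} that a positive proportion of plane cubics have a rational point. Applied to one fibre, it shows that $X_F(\Q)\neq\emptyset$ for an unspecified positive proportion of $F$. To our knowledge nothing better was known for $d\geq n+1$. Our first result is the following.

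\begin{theorem}\label{thm:bicubic}
Let $(n,d)=(2,3)$. The set of $F\in W(\Z)$ for which $X_F(\Q)$ is Zariski dense in $X_F$ has lower density greater than $0.99$.
\end{theorem}

For comparison, Bhargava \cite{Bha} conjectures that only one third of the everywhere locally soluble plane cubics have a rational point.

\subsection{The Hasse principle under a local condition}

Theorem \ref{thm:bicubic} comes from a result about $100\%$ of the members of an explicit family.

\begin{definition}\label{def:fav}
Let $C$ be a smooth plane cubic over $\Q_p$ with Jacobian $E$. We call $C$, and any form defining it, \emph{favourable} if $E(\Q_p)[3]=0$ and the following hold.
\begin{enumerate}
\item If $p=3$, then $C$ has a $\Q_3$-point but no flex defined over $\Q_3$.
\item If $p=5$, then $E$ has good ordinary reduction.
\item If $p\equiv\pm1\bmod 5$ and $v_p(j(E))<0$, then $5\nmid v_p(j(E))$.
\end{enumerate}
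Let $\mathcal A_p$ be the set of $F\in W(\Z_p)$ for which the fibre of $\pi$ over some point of $\PP^n(\Q_p)$ is favourable. We call $F\in W(\Z)$ \emph{admissible} if $F\in\mathcal A_p$ for all primes $p$.
\end{definition}

A favourable cubic has a $\Q_p$-point (see \S\ref{s:orbits}), so $X_F$ is everywhere locally soluble when $F$ is admissible.

\begin{theorem}\label{thm:main}
Let $n\geq2$ and $d\geq1$. Then $X_F(\Q)$ is infinite for all admissible $F$ outside a set of density $0$.

More precisely, for every $\varepsilon>0$ there is a finite set $\mathcal T\subset\PP^n(\Q)$ with the following property. For all admissible $F$ outside a set of upper density at most $\varepsilon$, some fibre of $\pi$ over $\mathcal T$ is smooth and has infinitely many rational points.
\end{theorem}

No conjecture is assumed, and $d$ may be arbitrarily large. Admissibility turns out to be a mild condition.

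\begin{theorem}\label{thm:density}
Let $n\geq 2$ and $d\geq3$. The admissible forms have density $\prod_p\vol\mathcal A_p$. This product is greater than $0.99$, and it is greater than $0.9999$ if $n\geq3$.
\end{theorem}

\begin{example}
More than $99.99\%$ of the Calabi--Yau fourfolds of bidegree $(4,3)$ in $\PP^3\times\PP^2$ have infinitely many rational points. For every $d\geq4$, so do more than $99\%$ of the threefolds of bidegree $(d,3)$ in $\PP^2\times\PP^2$, which have Kodaira dimension $2$.
\end{example}

We do not prove the Hasse principle for $100\%$ of all $F$. The next example shows what is left out.

\begin{example}
Let $(n,d)=(2,3)$ and $p\neq3$. Suppose that $F\equiv N(t)f(x,y,z)\bmod p$, where $N$ is a norm form for $\F_{p^3}/\F_p$ and $f$ defines a smooth cubic whose number of $\F_p$-points is divisible by $3$. Every $p$-adic fibre then has a point, but none is favourable. To treat such $F$ one would need to know more about the images of Mordell--Weil generators in the groups $E(\Q_p)/3E(\Q_p)$ than the known Selmer averages provide.
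\end{example}

\subsection{Plan of the paper and ingredients of the proof}

We compare a weighted count of soluble fibres with a local model, in mean square over $F$. Comparisons of this kind are used in \cite{BLS,SS,FS}. The difficulty here is that soluble plane cubics are not known to be equidistributed. For all we know, they could almost avoid the small real regions and residue classes in which the fibres of a given $X_F$ lie.

In \S\ref{sec:selmer} we show that a family of elliptic curves with many odd root numbers has many curves with a suitable rational point. Following Bhargava and Skinner \cite{BSk}, we combine Selmer averages, the equidistribution of Selmer elements at one prime, and a converse to the theorem of Gross--Zagier and Kolyvagin.

The main work is in \S\ref{sec:weights}. We weight the cubics by conditions at auxiliary primes, so that the soluble ones occupy at least $1\%$ of each given region. Two primes of cuspidal reduction provide a quadratic twist which reverses the root number; twists are used for this purpose in \cite{BS3,BSk}. Primes of type $I_2$ provide several integral models of each cubic, and adelic mixing moves these into the given region. All of these degenerations have codimension $2$, so a typical $X_F$ has enough fibres of each kind when $n\geq2$.

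In \S\ref{sec:variance} we average over many disjoint sets of auxiliary primes, which behave independently, and prove Theorem \ref{thm:main}. Theorems \ref{thm:density} and \ref{thm:bicubic} are proved in \S\ref{sec:local}.

\begin{notation}
We write $V$ for the $10$-dimensional space of ternary cubic forms, $C_f$ for the curve $f=0$, and $F_t\in V$ for the form $F(t;\cdot)$. For $f\in V(\Q)$ we put $\theta(f)=1$ if $C_f$ is smooth and $C_f(\Q)$ is infinite, and $\theta(f)=0$ otherwise. The letter $S$ denotes a finite set of primes containing $2$, $3$ and $5$, and $\A_S=\R\times\prod_{p\in S}\Z_p$. We use Lebesgue measure on $\R$ and the Haar probability measure on $\Z_p$. Finally, $\lambda_p=(1-p^{-2})(1-p^{-3})$.
\end{notation}

\section{Ternary cubic forms and Selmer groups}\label{sec:selmer}

\subsection{Orbits and measures}\label{s:orbits}

The group $G=\mathrm{PGL}_3$ acts on $V$ by
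\[
(g\cdot f)(x,y,z)=\det(g)^{-1}f((x,y,z)g).
\]
Let $c=(c_4,c_6)$ be the invariants of degrees $4$ and $6$ which take their usual values on Weierstrass cubics, and let $1728\Delta=c_4^3-c_6^2$. If $e=(e_4,e_6)$ satisfies $\Delta(e)\neq0$, then every cubic with invariants $e$ has Jacobian
\[
E_e:\quad y^2=x^3-27e_4x-54e_6 .
\]
We use the following facts, for which see \cite[\S2.3, \S3]{BS3} and \cite[Thm.~1.1]{CFS}.

\begin{enumerate}
\item[(O1)] Over a field $K$ of characteristic $0$, the $G(K)$-orbits with invariants $e$ inject naturally into $H^1(K,E_e[3])$, and their stabilisers are isomorphic to $E_e(K)[3]$. The orbits of cubics with a $K$-point correspond bijectively to $E_e(K)/3E_e(K)$. The class $0$ corresponds to the cubics with a flex over $K$.
\item[(O2)] If $e$ is the pair of invariants of a Weierstrass equation over $\Z_p$, then every $G(\Q_p)$-orbit of soluble cubics with invariants $e$ meets $V(\Z_p)$.
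\item[(O3)] Give $G(\Q_v)$ the measure $|1152|_v^{-1}|\omega|_v$, where $\omega$ generates the invariant top forms on $G$ over $\Z$. If $s$ is a local analytic section of $c$ over $\Delta\ne0$, then $(g,e)\mapsto g\cdot s(e)$ is a local isomorphism which preserves measure.
\end{enumerate}

The constant $1/1152$ is the constant $4/9$ of \cite{BS3}, where the invariants are $c_4/16$ and $c_6/32$. We have $\vol G(\Z_3)=9\lambda_3$ and $\vol G(\Z_p)=\lambda_p$ for $p\geq5$. Let $\mathcal F$ be the usual fundamental domain for $G(\Z)\backslash G(\R)$. Then $\mathcal F\times G(\widehat\Z)$ is a fundamental domain for $G(\Q)\backslash G(\A_\Q)$, and it has volume $3$.

Suppose that $v=\infty$, or that $v=p\neq3$ and $E_e(\Q_p)[3]=0$. Then $H^1(\Q_v,E_e[3])=0$, by local duality and the Euler characteristic formula in the second case. So there is only one orbit with invariants $e$, and it is soluble. If $E_e(\Q_3)[3]=0$, then $E_e(\Q_3)/3E_e(\Q_3)$ has order $3$, and its two non-zero classes are the favourable orbits. For every $p$, the favourable forms make up an open $G(\Q_p)$-invariant set.

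\subsection{Counting in windows}

For $\mathcal C\subset V(\A_S)$, $R\subset\A_S^2$ and $B\geq1$, we let
\begin{align*}
\mathcal C(B)&=\{f\in V(\Z):(f/B,(f)_{p\in S})\in\mathcal C\},\\
R(B)&=\{e\in\Z^2:((e_4/B^4,e_6/B^6),(e)_{p\in S})\in R,\ \ p^2\nmid\Delta(e)\text{ for all }p\notin S\}.
\end{align*}
A \emph{window over $S$} is a product $R=R_\infty\times\prod_{p\in S}R_p$ of positive volume, where $R_\infty\subset\R^2$ is a compact rectangle, each $R_p\subset\Z_p^2$ is compact and open, and no factor meets $\Delta=0$. A \emph{section} over $R$ is a collection $s=(s_v)$ of analytic sections of $c$ over the $R_v$, such that $s_p(R_p)\subset V(\Z_p)$ for $p\in S$. The square-free sieve for $\Delta$ (see \cite[Thm.~3.17]{BS2} and its proof) gives
\begin{equation}\label{eq:count}
\#R(B)\sim\kappa_SB^{10}\vol R,\qquad \kappa_S=\prod_{p\notin S}(1-2p^{-2}+p^{-3})>0.89.
\end{equation}

The next two lemmas are results of Bhargava and Shankar, except that we restrict the invariants to a rectangle.

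\begin{lemma}\label{lem:tight}
Let $s$ be a section over a window $R$, and let $\mathcal B\subset\mathcal F\times\prod_{p\in S}G(\Z_p)$ have boundary of measure $0$. The number of forms in $(\mathcal B\cdot s(R))(B)$ without a rational flex is at most $(\vol\mathcal B\cdot\vol R+o(1))B^{10}$.
\end{lemma}

\begin{proof}
Extend $s_\infty$ piecewise over the non-singular part of a region $\max(|e_4|^3,e_6^2)\leq X$ containing $R_\infty$. Let $\mathcal D\subset V(\R)$ be the multiset obtained by applying $\mathcal F$ to this section. By \cite[Thm.~8 and \S2]{BS3}, the number of integral forms in $B\mathcal D$ without a rational flex is asymptotic to $B^{10}\vol\mathcal D$. Neither quantity depends on the choice of section.

Let $\mathcal D'$ be a part of $\mathcal D$ with boundary of measure $0$, and fix a residue class modulo an integer $m$. Forms with a rational flex have density $0$ in bounded regions. Exhausting $\mathcal D'$ by bounded sets, we see that the number of forms in $B\mathcal D'$ which lie in the class and have no rational flex is at least $(m^{-10}\vol\mathcal D'+o(1))B^{10}$. The same bound holds for the other classes and for the complement of $\mathcal D'$. These lower bounds add up to the known total, so each is an asymptotic formula. The lemma follows from (O3), on approximating $\mathcal B\cdot s(R)$ from outside by finite unions of such sets.
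\end{proof}

Let $\Sel_3^0(E)$ be the kernel of the localisation map $\Sel_3(E)\to E(\Q_3)/3E(\Q_3)$.

\begin{lemma}\label{lem:averages}
Let $R$ be a window such that $E_e(\Q_3)[3]=0$ for all $e\in R_3$. As $B\to\infty$, the averages of $\#\Sel_3(E_e)$, $\#\Sel^0_3(E_e)$ and $\#\Sel_5(E_e)$ over $e\in R(B)$ tend to $4$, $2$ and $6$, respectively.
\end{lemma}

\begin{proof}
After dividing the $R_p$ into small discs and rescaling the equations, the non-archimedean conditions define large families in the sense of \cite{BS3}. For a region of bounded height in place of $R_\infty$, the averages $4$ and $6$ are \cite[Thm.~27]{BS3} and \cite[Thm.~31]{BS5}. Keeping only one of the three classes at $3$ divides the local mass by $3$, and gives the average $1+3/3=2$ for $\Sel_3^0$; see \cite[\S4.2]{BSk} and \cite[Thm.~2.1]{BSS}.

In each case the non-identity Selmer elements are counted as the irreducible integral points of a dilate of a multiset $\mathcal D$ as above. The points are weighted by a product $\prod_p\phi_p$, where $0\leq\phi_p\leq1$ and $\phi_p$ is locally constant almost everywhere. The cited results show that this count is asymptotic to the volume times $\prod_p\int\phi_p$.

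The second paragraph of the previous proof applies equally to the representation used in \cite{BS5}. Truncating the product $\prod_p\phi_p$, we obtain the expected upper bound both for the part of $\mathcal D$ above $R_\infty$ and for its complement. As the total is known, both bounds are asymptotic formulae. The volume of the part above $R_\infty$ is proportional to the area of $R_\infty$, and so is the number of curves. Hence the averages are unchanged.
\end{proof}

\subsection{Curves of rank one}

We need two further theorems about an elliptic curve $E$ over $\Q$.

\begin{enumerate}
\item[(P)] (Dokchitser--Dokchitser \cite{DD}.) If $E(\Q)[p]=0$, then the root number of $E$ is $(-1)^{\dim\Sel_p(E)}$.
\item[(Z)] (W.~Zhang \cite{Zha}; see also \cite[Thm.~9]{BSZ}.) Suppose that $E$ has good ordinary reduction at $5$ and surjective mod $5$ Galois representation. Suppose that $5\nmid v_p(j(E))$ for at least two primes $p$ of multiplicative reduction, and for all such primes with $p\equiv\pm1\bmod5$. If $\#\Sel_5(E)=5$, then $E(\Q)$ has rank $1$.
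\end{enumerate}

We call $e\in\Z^2$ \emph{productive} if $E_e(\Q)$ has rank $1$, has no $3$-torsion, and maps onto $E_e(\Q_3)/3E_e(\Q_3)$.

\begin{proposition}\label{prop:rankone}
Let $R$ be a window over $S$ which has a section with favourable values at every $p\in S$. Suppose that for two primes $q\in S$ all the curves $E_e$ with $e\in R_q$ have reduction type $I_2$. Let $\rho$ be the proportion of $e\in R(B)$ for which $E_e$ has root number $-1$. Then for all large $B$, the proportion of productive $e\in R(B)$ is at least $\frac34\rho-\frac16$.
\end{proposition}

\begin{proof}
By \cite{Duk}, the mod $3$ and mod $5$ representations of $E_e$ are surjective for all but $o(B^{10})$ of the $e\in R(B)$. Write $\sigma=\#\Sel_3(E_e)$ and $\sigma_0=\#\Sel^0_3(E_e)$, so that $\sigma\in\{\sigma_0,3\sigma_0\}$. Let $a=1$ if $(\sigma,\sigma_0)=(3,1)$ and $a=0$ otherwise. Let $r\in\{0,1\}$ be the parity of $\dim\Sel_3(E_e)$. Then
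\[
8a\geq 6r+3+\sigma-4\sigma_0 .
\]
Indeed, equality holds if $\sigma\leq3$. Otherwise $\sigma-4\sigma_0\leq-\sigma/3$, which is at most $-3$ when $r=0$ and at most $-9$ when $r=1$. By (P) and Lemma \ref{lem:averages}, the average of $a$ is therefore at least $(6\rho-1)/8-o(1)$.

Lemma \ref{lem:averages} also shows that $\#\Sel_5(E_e)\geq125$ for a proportion at most $5/124+o(1)$. Discard these curves, and those with a non-surjective representation. If $a=1$ for one of the remaining curves, then $\#\Sel_5(E_e)=5$ by (P), so $E_e$ has rank $1$ by (Z). Thus $E_e(\Q)/3E_e(\Q)=\Sel_3(E_e)$ and $e$ is productive. It remains to note that $1/8+5/124<1/6$.
\end{proof}

\section{Soluble cubics in prescribed regions}\label{sec:weights}

\subsection{Weights}

For primitive vectors $t,t'$ of length $n+1$ over $\Z$ or $\Z_p$, let $\g(t,t')$ be the greatest common divisor of their $2\times2$ minors.

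\begin{lemma}\label{lem:pairs}
Over $\Z$ or $\Z_p$, the map $W\to V$, $F\mapsto F_t$, is surjective, and
\[
\{F_{t'}:F\in W,\ F_t=0\}=\g(t,t')V.
\]
\end{lemma}

\begin{proof}
We may assume that $t=(1,0,\dots,0)$ and $t'=(u,\g,0,\dots,0)$ with $u,\g$ coprime. If $F_t=0$, then $F_{t'}=\sum_{i=1}^du^{d-i}\g^if_i$, where the $f_i\in V$ are arbitrary.
\end{proof}

A \emph{weight} at a finite set of primes $A$ is a non-negative locally constant function $w$ on $\prod_{p\in A}V(\Z_p)$ with integral $1$. We put
\[
\Gamma_w(t,t')=\int_{\prod_{p\in A}W(\Z_p)}w(F_t)w(F_{t'})\,\mathrm dF .
\]
The \emph{energy} $\mathcal E(w)$ is the average of $\Gamma_w(t,t')$ over all pairs of primitive vectors in $\prod_{p\in A}\Z_p^{n+1}$. It equals the mean square over $F$ of the average of $w(F_t)$ over $t$. Hence $\mathcal E$ is convex, and it is multiplicative on products of weights at disjoint sets of primes.

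\begin{lemma}\label{lem:energy}
Let $w$ be a weight at a single prime $p$. Suppose that for all $m\geq1$ the mean of $w$ on each residue class modulo $p^m$ is at most $3p^{2\min(m,4)}$. Then $\mathcal E(w)\leq13$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:pairs}, once $F_t$ is given, $F_{t'}$ is uniformly distributed in a residue class modulo $\g(t,t')$. Thus
\[
\Gamma_w(t,t')\leq1+\sum_{1\leq m\leq 4,\ p^m\mid\g(t,t')}3p^{2m}.
\]
The probability that $p^m\mid\g(t,t')$ is $1/\#\PP^n(\Z/p^m\Z)$. This is at most $p^{-2m}$, because $n\geq2$.
\end{proof}

A \emph{cell over $S$} is a set $\mathcal C=\mathcal Q\times\prod_{p\in S}\mathcal C_p\subset V(\A_S)$, where $\mathcal Q$ is a cube whose closure does not meet $\Delta=0$, and $\mathcal C_p$ is a residue class modulo a power of $p$ which consists of favourable forms. The rest of this section is devoted to the following result.

\begin{proposition}\label{prop:weight}
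Given finitely many cells over $S$, there is a constant $\mathcal E_0$ with the following property. For every $Y\geq\max S$ there is a weight $w$ at a set of primes greater than $Y$, such that $\mathcal E(w)\leq\mathcal E_0$ and, for each of the cells $\mathcal C$,
\[
\liminf_{B\to\infty}\frac1{\#\mathcal C(B)}\sum_{f\in\mathcal C(B)}w(f)\theta(f)\geq\frac1{100}.
\]
\end{proposition}

It will be essential that the lower bound is absolute and that $\mathcal E_0$ does not depend on $Y$.

\subsection{Auxiliary primes}

For a prime $q\geq7$, consider the forms
\begin{equation}\label{eq:nodal}
y^2z-x^3-bx^2z-b'z^3,\qquad b\in\Z_q^\times,\quad \Big(\frac bq\Big)\not\equiv q\bmod3,\quad v_q(b')=2.
\end{equation}
Their invariants are
\begin{equation}\label{eq:bb}
(16b^2,\,-64b^3-864b').
\end{equation}
This map is injective and has Jacobian determinant $-2^{10}3^3b$. Its image $\Lambda_q$ therefore has volume $\frac12(1-1/q)^2q^{-2}$, and \eqref{eq:nodal} defines a section $s_q$ over $\Lambda_q$. The curves have type $I_2$, and their reductions have $q-(\frac bq)$ smooth points, so they are favourable. Let $a_q=\mathrm{diag}(q,q,1)\in G(\Q_q)$. It takes \eqref{eq:nodal} to
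\[
y^2z-qx^3-bx^2z-q^{-2}b'z^3,
\]
which is again integral.

Next, for distinct primes $\ell,\ell'\geq7$, put
\[
e^0(u,u')=(\ell\ell'^3u,\ \ell^2\ell'^5u'),\qquad e^1(u,u')=(\ell^3\ell'u,\ \ell^5\ell'^2u').
\]
For $i\in\{0,1\}$ let
\begin{align*}
\Lambda^i_\ell&=\{e^i(u,u'):u,u'\in\Z_\ell,\ (\tfrac u\ell)=-1\},\\
\Lambda^i_{\ell'}&=\{e^i(u,u'):u,u'\in\Z_{\ell'},\ (\tfrac u{\ell'})=1\}.
\end{align*}
Over these sets we use the section $s_p(e)=y^2z-x^3+\frac{e_4}{48}xz^2+\frac{e_6}{864}z^3$, where $p\in\{\ell,\ell'\}$. The curves have type $III$ or $III^*$, so they too are favourable.

\begin{lemma}\label{lem:aux}
Let $U=G(\Z_p)\,a\cdot s_p(\Lambda)$, where $(p,\Lambda,a)$ is one of
\[
(q,\Lambda_q,1),\quad(q,\Lambda_q,a_q),\quad(\ell,\Lambda_\ell^i,1),\quad(\ell',\Lambda^i_{\ell'},1).
\]
Then $U$ is a compact open subset of $V(\Z_p)$ of volume $\lambda_p\vol\Lambda$, and the weight $\mathbf 1_U/\vol U$ has energy at most $13$.
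\end{lemma}

\begin{proof}
The stabilisers are trivial by (O1), so the first claim follows from (O3). For the second we apply Lemma \ref{lem:energy}. If $p=q$, the weight is at most $3q^2$ everywhere.

If $p\in\{\ell,\ell'\}$, the weight is at most $3p^8$ everywhere. Moreover, every $f\in U$ reduces to a form in the $G(\F_p)$-orbit of $y^2z-x^3$, and the derivative of $c$ is surjective at such forms. Hence $c$ takes the uniform measure on the class of $f$ modulo $p^m$ to the uniform measure on a class modulo $p^m$ in $\Z_p^2$. So $U$ has relative measure at most $p^{2m}\vol\Lambda$ in the class of $f$, and the mean of the weight there is at most $p^{2m}/\lambda_p$.
\end{proof}

\subsection{Root numbers}

\begin{lemma}\label{lem:twist}
Let $R$ be a window over $S$. Let $M$ be divisible by $8$ and by every $p\in S$, and suppose that each $R_p$ is a union of classes modulo $M$. Let $\ell\equiv\ell'\equiv1\bmod M$ be distinct primes, with $\ell/\ell'$ sufficiently close to $1$ in terms of $R_\infty$. Put $R^i=R\times\Lambda_\ell^i\times\Lambda^i_{\ell'}$, and let $\rho_i$ be the proportion of $e\in R^i(B)$ for which $E_e$ has root number $-1$. Then $\rho_0+\rho_1\geq0.99$ for all large $B$.
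\end{lemma}

\begin{proof}
The map $e^0(u,u')\mapsto e^1(u,u')$, for $u,u'\in\Z$, matches the non-archimedean conditions defining $R^0(B)$ with those defining $R^1(B)$. It multiplies the coordinates by $(\ell/\ell')^2$ and $(\ell/\ell')^3$. By \eqref{eq:count}, it therefore gives a bijection between subsets containing at least $99\%$ of $R^0(B)$ and of $R^1(B)$. It suffices to show that it reverses the root number.

The map twists $E_e$ by $\ell\ell'$, which is a square in $\R$ and in $\Q_p$ for $p\in S$. At $p\in\{\ell,\ell'\}$, types $III$ and $III^*$ both have local root number $(\frac{-2}p)$ \cite{Roh}. At any other prime we have $v_p(\Delta)\leq1$, and the twist multiplies the local root number by $(\frac p{\ell\ell'})^{v_p(\Delta)}$. The Jacobi symbol $(\frac\cdot{\ell\ell'})$ is trivial on $-1$ and on $S$, and
\[
1728\Delta(e^0(u,u'))=\ell^3\ell'^9(u^3-\ell\ell'u'^2).
\]
So the global root number is multiplied by $(\frac{u^3-\ell\ell'u'^2}{\ell\ell'})=(\frac u\ell)(\frac u{\ell'})=-1$.
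\end{proof}

\subsection{Mixing}

We use the following theorem of Gorodnik, Maucourant and Oh \cite[Cor.~1.12]{GMO}. If $\Phi_0\in L^2(G(\Q)\backslash G(\A_\Q))$ is orthogonal to all automorphic characters, then $\langle\Phi_0(\cdot\,g),\Phi_0\rangle\to0$ as $g\to\infty$ in $G(\A_\Q)$.

Let $\Omega\subset G(\A_S)$ be compact of positive volume, and let $\Omega'=\Omega\times\prod_{p\notin S}G(\Z_p)$. For distinct primes $q_1,\dots,q_k\notin S$ and $g\in G(\A_\Q)$, put
\begin{equation}\label{eq:Theta}
\Theta(g)=\frac1k\sum_{j=1}^k\#\{\gamma\in G(\Q):\gamma g\in\Omega'a_{q_j}\}.
\end{equation}

\begin{lemma}\label{lem:mixing}
Let $M$ be divisible by $9$ and by every $p\in S$. Let $k$ be sufficiently large in terms of $\Omega$, and let the $q_j$ be sufficiently large in terms of $\Omega$ and $k$. Suppose that every reduced class modulo $M$ contains equally many $q_j$. Then $\Theta\geq\frac18\vol\Omega$ outside a subset of $G(\Q)\backslash G(\A_\Q)$ of volume at most $1/200$.
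\end{lemma}

\begin{proof}
The function $\Phi(g)=\#\{\gamma\in G(\Q):\gamma g\in\Omega'\}$ is bounded, and its mean is $\mu=\frac13\vol\Omega'\geq\frac14\vol\Omega$. The automorphic characters of $G$ are the $\chi\circ\det$ with $\chi^3=1$. Those occurring in $\Phi$ are unramified outside $S$, so they come from Dirichlet characters modulo $M$. Write
\[
\Phi=\mu+\sum_{\chi\neq1}\mu_\chi\,(\chi\circ\det)+\Phi_0,
\]
where $\Phi_0$ is orthogonal to all automorphic characters. Since $\sum_j\chi(\det a_{q_j})=0$ for $\chi\neq1$, we have
\[
\Theta(g)-\mu=\frac1k\sum_{j=1}^k\Phi_0(ga_{q_j}^{-1}).
\]
For $j\neq j'$, the element $a_{q_j}^{-1}a_{q_{j'}}$ tends to infinity with $q_j$. Hence $\|\Theta-\mu\|_2^2\leq2\|\Phi\|_2^2/k$ once the primes are large. The lemma follows from Chebyshev's inequality.
\end{proof}

\subsection{Proof of Proposition \ref{prop:weight}}

By a \emph{box} we mean a set $\mathcal X=\Omega\cdot s(R)$, where $s$ is a section over a window $R$ over $S$, the set $\Omega\subset G(\A_S)$ is a compact neighbourhood of $1$ with boundary of measure $0$, and $(g,e)\mapsto g\cdot s(e)$ is injective on $\Omega\times R$. By (O3) we have $\vol\mathcal X=\vol\Omega\cdot\vol R$. Every interior point of a cell has arbitrarily small neighbourhoods of bounded eccentricity which are boxes. By Vitali's covering theorem, applied at each place, each cell contains finitely many disjoint boxes which fill at least half of its volume. Fix such boxes. It suffices to prove that
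\begin{equation}\label{eq:goal}
\sum_{f\in\mathcal X(B)}w(f)\theta(f)\geq\frac1{50}B^{10}\vol\mathcal X
\end{equation}
for each of them and for all large $B$.

\subsubsection{Choice of the weight}
Choose $M$ divisible by $72$ and by every $p\in S$, such that all the sets $R_p$ which occur are unions of classes modulo $M$. Choose a multiple $k$ of $\varphi(M)$ which is large enough for Lemma \ref{lem:mixing} to apply to every box. These choices do not depend on $Y$. Next choose $q_1,\dots,q_k>Y$ as in that lemma. Finally choose distinct primes $\ell\equiv\ell'\equiv1\bmod Mq_1\cdots q_k$ whose ratio is close enough to $1$ for Lemma \ref{lem:twist} to apply to every $R_\infty$. This is possible by the prime number theorem in arithmetic progressions.

Let $A=\{q_1,\dots,q_k,\ell,\ell'\}$ and $s_A=(s_p)_{p\in A}$. For $i\in\{0,1\}$ and $1\leq j\leq k$, put
\[
\Lambda^i=\Lambda_{q_1}\times\dots\times\Lambda_{q_k}\times\Lambda^i_\ell\times\Lambda^i_{\ell'},\qquad
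U^{i,j}=\Big(\prod_{p\in A}G(\Z_p)\Big)a_{q_j}\cdot s_A(\Lambda^i).
\]
We take
\[
w=\frac1{2k}\sum_{i,j}\frac{\mathbf 1_{U^{i,j}}}{\vol U^{i,j}}.
\]
By Lemma \ref{lem:aux} we have $\vol U^{i,j}\leq\vol\Lambda^i$ and $\mathcal E(w)\leq\mathcal E_0:=13^{k+2}$.

\subsubsection{The lower bound}
Fix one of the boxes $\mathcal X=\Omega\cdot s(R)$. The sets $R^i=R\times\Lambda^i$ are windows over $S\cup A$, and their sections $(s,s_A)$ have favourable values. Let $\tau_i$ be the proportion of productive $e\in R^i(B)$. Apply Proposition \ref{prop:rankone} to the $R^i$, and Lemma \ref{lem:twist} to $R\times\prod_j\Lambda_{q_j}$. For large $B$ we obtain
\begin{equation}\label{eq:tau}
\tau_0+\tau_1\geq\tfrac34\cdot0.99-\tfrac13>0.4.
\end{equation}

Let $e\in R^i(B)$ be productive. Choose a point of $E_e(\Q)$ whose class in $E_e(\Q_3)/3E_e(\Q_3)$ is that of $s_3(e)$. By (O1) it gives a form $f\in V(\Q)$ with $c(f)=e$ and $\theta(f)=1$. This form has no rational flex and has trivial stabiliser in $G(\Q)$. At $\infty$, and at each prime of $S\cup A$ other than $3$, there is only one orbit with the given invariants. Using (O2) at the remaining primes, we find $g\in G(\A_\Q)$ such that
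\begin{gather*}
f/B=g_\infty\cdot s_\infty(e_4/B^4,e_6/B^6),\\
f=g_p\cdot s_p(e)\ \text{ for }p\in S\cup A,\qquad f\in g_p\cdot V(\Z_p)\ \text{ for }p\notin S\cup A.
\end{gather*}
After translating $f$ and $g$ by $G(\Q)$ we may assume that $g\in\mathcal F\times G(\widehat\Z)$. Then $f$ is integral.

On $\mathcal F\times G(\widehat\Z)$, the function $\Theta$ depends only on the components at $S\cup A\cup\{\infty\}$. The condition $\Theta<\frac18\vol\Omega$ defines a subset of $\mathcal F\times\prod_{p\in S\cup A}G(\Z_p)$ whose boundary has measure $0$, and whose volume is at most $1/100$ by Lemma \ref{lem:mixing}. So by Lemma \ref{lem:tight} and \eqref{eq:count}, the number of productive $e\in R^i(B)$ with $\Theta(g)\geq\frac18\vol\Omega$ is at least
\[
(0.89\tau_i-0.01-o(1))B^{10}\vol R\cdot\vol\Lambda^i .
\]

Now suppose that $\gamma\in G(\Q)$ satisfies $\gamma g\in\Omega'a_{q_j}$. Then $\gamma\cdot f$ lies in $\mathcal X(B)$ and in $U^{i,j}$, and $\theta(\gamma\cdot f)=1$. Different pairs $(e,\gamma)$ give different forms. By \eqref{eq:Theta}, each $e$ therefore contributes at least $\Theta(g)/(2\vol\Lambda^i)$ to the sum in \eqref{eq:goal}. By \eqref{eq:tau}, that sum is at least
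\[
\frac{0.89\cdot0.4-0.02-o(1)}{16}\,B^{10}\vol\Omega\cdot\vol R=(0.021-o(1))B^{10}\vol\mathcal X.
\]
This proves \eqref{eq:goal}. \qed

\section{The variance of the number of soluble fibres}\label{sec:variance}

\subsection{Set-up}

Let $P\geq5$ and let $S$ be the set of primes up to $P$. Let $M$ be an integer whose prime divisors are exactly the elements of $S$. We call a class $F^\circ\in W(\Z/M\Z)$ \emph{favourable} if there is a primitive $t^\circ\in(\Z/M\Z)^{n+1}$ such that, for all $p\in S$, every form in $F^\circ_{t^\circ}+MV(\Z_p)$ is favourable.

\begin{proposition}\label{prop:class}
For every favourable class $F^\circ$ there is a finite set $\mathcal T$ of primitive vectors in $\Z^{n+1}$ with the following property. The forms $F\equiv F^\circ\bmod M$ with $\theta(F_t)=0$ for all $t\in\mathcal T$ have upper density $O(P^{-1/2})$ relative to the class. The implied constant is absolute.
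\end{proposition}

We take $\mathcal T$ to be the set of primitive $t\equiv t^\circ\bmod M$ in $[-T,T]^{n+1}$, for a large $T$. We write $\Av_t$ for the average over $\mathcal T$, and $\Av_F$ for the average over the $F\equiv F^\circ\bmod M$ with $|F|\leq H$. We put $B=HT^d$. We first choose a modulus $N$, a mesh $\delta$ and a weight $w$. We then choose $T$, and finally let $H\to\infty$.

\subsubsection{The modulus}
Let $N$ be a power of $M$. Call $(t,t')\in\mathcal T^2$ \emph{exceptional} if $M\g(t,t')\nmid N$. The $2\times2$ minors vanish in codimension $n\geq2$. By Ekedahl's sieve \cite{Eke}, \cite[Lem.~20, 21]{PS}, the limiting proportion of pairs for which $\g(t,t')$ has a prime factor greater than $P$ is at most $\sum_{p>P}p^{-2}<1/P$. We may therefore choose $N$ so that the proportion of exceptional pairs is at most $2/P$ for all large $T$.

\subsubsection{The mesh}
Partition $V(\R)$ into half-open cubes of side $\delta$. Call a cube \emph{singular} if its closure meets $\Delta=0$. For the moment let $F$ be uniformly distributed in $\{F\in W(\R):|F|\leq1\}$. If $\tau,\tau'\in[-1,1]^{n+1}$ are linearly independent, then $(F_\tau,F_{\tau'})$ has a compactly supported, Riemann integrable density $\psi_{\tau,\tau'}$. Let $\bar\psi_{\tau,\tau'}$ be obtained by averaging it over each product of two cubes, and put
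\[
\eta(\tau,\tau')=\|\psi_{\tau,\tau'}-\bar\psi_{\tau,\tau'}\|_1 .
\]
The function $\eta$ is continuous, is at most $2$, and tends to $0$ pointwise as $\delta\to0$. We choose $\delta$ so small that the mean of $\eta$ is less than $1/P$. We also require that, for uniformly distributed $\tau$, the form $F_\tau$ lies in the closure of a singular cube with probability less than $1/P$.

\subsubsection{The weight}
The forms $F_t/B$ lie in a bounded set which is independent of $H$ and $T$. Consider the finitely many subsets $\mathcal C$ of $V(\A_S)$ given by a cube meeting this set and a class modulo $N$ lifting $F^\circ_{t^\circ}$. Those whose cube is not singular are cells. Let $\mathcal E_0$ be the constant attached to these cells by Proposition \ref{prop:weight}, and let $J\geq P\mathcal E_0$ be an integer. Applying the proposition $J$ times with increasing $Y$, we obtain weights $w_1,\dots,w_J$ at pairwise disjoint sets of primes outside $S$. Put $w=J^{-1}\sum_jw_j$. By independence,
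\begin{equation}\label{eq:Gamma}
\Gamma_w=1-\frac1J+\frac1{J^2}\sum_{j=1}^J\Gamma_{w_j}.
\end{equation}

For $f\in\mathcal C(B)$ let $h(f)$ be the mean of $w\theta$ over $\mathcal C(B)$, and put
\[
\xi(f)=w(f)\theta(f)-h(f).
\]
Then $\xi$ has sum $0$ on each $\mathcal C(B)$. As $H\to\infty$ we have $0\leq h\leq1+o(1)$, so that $|\xi|\leq w+1+o(1)$. Moreover, $h\geq1/100-o(1)$ away from the singular cubes.

\subsection{Proof of Proposition \ref{prop:class}}

We claim that for all large $T$,
\begin{equation}\label{eq:variance}
\limsup_{H\to\infty}\Av_F\big(\Av_t\,\xi(F_t)\big)^2\leq14/P .
\end{equation}
We expand the square and estimate $\Av_F\,\xi(F_t)\xi(F_{t'})$ for each pair $(t,t')$.

Suppose first that the pair is not exceptional. By Lemma \ref{lem:pairs}, the image of the class $F^\circ$ under $F\mapsto(F_t,F_{t'})$ is a coset $L$ of a lattice containing $NV(\Z)^2$. Let $I$ be the index of this lattice. Counting lattice points in the fibres of the map, we see that the distribution of $(F_t,F_{t'})$ is within $o(1)$ in total variation of the measure which gives $(f,f')\in L$ the mass
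\[
IB^{-20}\,\psi_{t/T,\,t'/T}(f/B,f'/B).
\]
If we replace $\psi$ by $\bar\psi$, this measure becomes constant on each product $\mathcal C(B)\times\mathcal C'(B)$, and so the integral of $\xi(f)\xi(f')$ becomes $0$. The function $(w(f)+1)(w(f')+1)$ has mean $4$ and has period coprime to $N$. Bounding the error made in the replacement, we obtain
\[
|\Av_F\,\xi(F_t)\xi(F_{t'})|\leq4\eta(t/T,t'/T)+o(1).
\]

For an exceptional pair we use \eqref{eq:Gamma}, which gives
\[
|\Av_F\,\xi(F_t)\xi(F_{t'})|\leq\Gamma_w(t,t')+3+o(1)\leq4+\frac1{J^2}\sum_{j}\Gamma_{w_j}(t,t')+o(1).
\]

As $T\to\infty$, the set $\mathcal T/T$ equidistributes in $[-1,1]^{n+1}$, and $\mathcal T$ equidistributes among the primitive vectors at the primes outside $S$. We extend the sum of the non-negative terms $\Gamma_{w_j}(t,t')$ to all pairs. The average of our bounds over $\mathcal T^2$ then has upper limit at most
\[
\frac4P+4\cdot\frac2P+\frac{\mathcal E_0}J\leq\frac{13}P .
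\]
This proves \eqref{eq:variance}.

Let $\varsigma(F)$ be the proportion of $t\in\mathcal T$ for which $F_t/B$ lies in a singular cube. For large $T$ we have $\limsup_H\Av_F\,\varsigma(F)\leq1/P$. If $\theta(F_t)=0$ for all $t\in\mathcal T$, then $\xi(F_t)=-h(F_t)$ for all $t\in\mathcal T$, whence
\[
1\leq(100+o(1))\,|\Av_t\,\xi(F_t)|+\varsigma(F).
\]
By \eqref{eq:variance} and the Cauchy--Schwarz inequality, such $F$ have relative upper density at most $100\sqrt{14/P}+1/P$. \qed

\subsection{Proof of Theorem \ref{thm:main}}

The set $\mathcal A_p$ is open. It is defined by a first-order condition over $\Q_p$, so it is semi-algebraic \cite{Mac} and its boundary has measure $0$. Every element of $\prod_{p\in S}\mathcal A_p$ lies in a favourable class, and a class contained in a favourable class is favourable. Let $M$ be a large power of $\prod_{p\in S}p$. Then the favourable classes modulo $M$ contain all admissible forms outside a set of upper density at most $1/P$. Apply Proposition \ref{prop:class} to each of these classes, and take the union of the resulting sets $\mathcal T$. The forms which fail the conclusion have upper density $O(P^{-1/2})$. Since $P$ is arbitrary, the theorem follows. \qed

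\section{The proportion of admissible forms}\label{sec:local}

\subsection{Favourable cubics}

Let $\beta_p$ be the volume of the set of favourable forms in $V(\Z_p)$.

\begin{lemma}\label{lem:beta}
We have $\beta_2>0.55$, $\beta_3>0.46$, $\beta_5>0.457$, and $\beta_p>0.478$ for $p\geq7$.
\end{lemma}

\begin{proof}
By (O1) and (O3),
\begin{equation}\label{eq:mass}
\beta_p\geq\vol G(\Z_p)\int\#\{\text{favourable orbits with invariants $e$ which meet }V(\Z_p)\}\,\mathrm de .
\end{equation}
Recall that a curve with a point of order $3$ can be written, without changing its invariants, as
\begin{equation}\label{eq:three}
y^2+a_1xy+a_3y=x^3,\qquad\Delta=a_3^3(a_1^3-27a_3).
\end{equation}

\emph{The case $p\geq5$.} There are $p^2-p$ non-singular pairs $e\in\F_p^2$. There are $(p-1)^2$ non-singular pairs $(a_1,a_3)$, and $\pm(a_1,a_3)$ give the same $e$. So $3\nmid\#E_e(\F_p)$ for at least $(p^2-1)/2$ pairs $e$. All their lifts are favourable; for $p=5$, note that a supersingular curve over $\F_5$ has $6$ points. Thus $\beta_p\geq\frac12(1-p^{-2})\lambda_p$, which suffices.

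\emph{The case $p=3$.} Consider first the curves $y^2=x^3+bx^2+b'$ with $b\in\Z_3^\times$ and $b'\in\Z_3$. The map \eqref{eq:bb} is injective and multiplies volumes by $1/27$, and $\Delta=-16b'(4b^3+27b')$. The formal group is torsion-free, so a point of order $3$ is integral. Such a point gives an equation \eqref{eq:three} over $\Z_3$ with $a_1^2\equiv b\bmod3$. Then $b\equiv1\bmod3$ and $\Delta$ is a cube, so $b'$ is a cube. The cubes in $\Z_3$ have volume $3/13$. Hence the pairs $(b,b')$ without $3$-torsion have volume at least $\frac23-\frac1{13}=\frac{23}{39}$.

The curves $y^2=x^3+bx+b'$ with $b\in\Z_3^\times$ and $b'\in\Z_3$ have good supersingular reduction, so they have no $3$-torsion. Their invariants $(-48b,-864b')$ fill a further set of volume $2/243$. By (O2), each of the curves found contributes two orbits to \eqref{eq:mass}. Therefore
\[
\beta_3\geq2\cdot9\lambda_3\Big(\frac1{27}\cdot\frac{23}{39}+\frac2{243}\Big)>0.46 .
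\]

\emph{The case $p=2$.} We sort the $1024$ forms over $\F_2$ by their geometry, as in \cite{BCF}. The last column gives a lower bound for the probability that a random lift is favourable.
\[
\begin{array}{l|c|c}
\text{reduction}&\text{number of forms}&\text{probability}\\ \hline
\text{smooth, with }\#C_f(\F_2)\neq3&252&1\\
\text{irreducible with a split node}&84&6/7\\
\text{conic and a line through two of its $\F_2$-points}&84&32/49\\
\text{triangle of $\F_2$-lines}&28&222/343\\
\text{conic and a tangent line}&84&1/2\\
\text{irreducible with a cusp}&168&3/4
\end{array}
\]
An elliptic curve $E/\F_2$ is the Jacobian of $168/\#\mathrm{Aut}(E)$ forms. There are five such curves, with $1,\dots,5$ points and with $4,2,2,2,4$ automorphisms, respectively. This gives the first row. The other counts are elementary, as there are $28$ smooth conics, each with three points. In each row the reduction has a smooth $\F_2$-point, and the identity component of the N\'eron model will have a number of $\F_2$-points prime to $3$. So we need only control the component group.

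In the next three rows, a lift has local equations $uv=\varpi_i$ at the nodes. The nodes impose independent conditions on cubics, so the valuations of the $\varpi_i$ are independent, and each equals $m\geq1$ with probability $2^{-m}$. Each is thus congruent to $0,1,2\bmod3$ with probability $\frac17,\frac47,\frac27$. The component group is cyclic of order $\sum_iv_2(\varpi_i)$, which gives the stated values.

In the fifth row, the lift is regular with probability $1/2$, and it then has type $III$. In the last row we may take the reduction to be $y^2z+x^3$. The lift is regular, and so of type $II$, with probability $1/2$. With a further probability $1/4$, the coefficient of $z^3$ is $0\bmod4$ and that of $xz^2$ is $2\bmod4$. In that case $\frac14f(2x,2y,z)$ is a regular model of type $III$. Adding up, we obtain $\beta_2>564/1024>0.55$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:density}}

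We begin with the product formula. The $3$-torsion of the Jacobian of the universal smooth plane cubic has geometric monodromy group $\mathrm{SL}_2(\F_3)$. By Bertini's theorem the same holds over a general line in $V$. By specialisation it then holds for the restriction of a general $F$ to a coordinate line $L\subset\PP^n$. Spreading out, we find a non-zero integer polynomial $D_L$ in the coefficients of $F|_L$, such that it also holds modulo $p$ whenever $p\nmid D_L(F)$.

Both cosets of $\mathrm{SL}_2(\F_3)$ in $\mathrm{GL}_2(\F_3)$ contain a matrix without the eigenvalue $1$, and the genus of the associated covers is bounded in terms of $d$. By the Chebotarev theorem for curves, if $p$ is large and $p\nmid D_L(F)$, then some smooth fibre over $L(\F_p)$ has a number of points prime to $3$. Hence $F\in\mathcal A_p$.

Now let $L$ run over the sides of a coordinate triangle. No variable occurs in all three polynomials $D_L$, so they have no non-constant common factor. Thus for large $p$, every $F\notin\mathcal A_p$ reduces into a fixed subscheme of codimension at least $2$. By Ekedahl's sieve \cite[Lem.~20, 21]{PS}, the admissible forms have density
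\[
\prod_p\vol\mathcal A_p\geq1-\sum_p(1-\vol\mathcal A_p).
\]

It remains to bound the sum. If $m$ points of $\PP^n(\F_p)$ impose independent conditions on forms of degree $d$, then the fibres over fixed lifts of these points are independent and uniformly distributed in $V(\Z_p)$. Hence $1-\vol\mathcal A_p\leq(1-\beta_p)^m$. As $d\geq3$, we may take $m=7$ for $p=2$. We may take $m=10$ for $p\geq3$, since no non-zero cubic vanishes on all of $\PP^2(\F_p)$.

For $p\geq7$ we use all $m=\#\PP^n(\F_p)$ points. Let $I_t$ be the indicator that the fibre over a fixed lift of $t$ is favourable. Any four of the $I_t$ are independent. So the sum
\[
\sum_{\{t,t'\}}(\beta_p-I_t)(\beta_p-I_{t'})
\]
over pairs of distinct points has mean square $\binom m2\beta_p^2(1-\beta_p)^2$. It equals $\binom m2\beta_p^2$ when $F\notin\mathcal A_p$. Therefore
\[
1-\vol\mathcal A_p\leq\frac{(1-\beta_p)^2}{\beta_p^2\binom m2}\leq2.4\,p^{-2n}.
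\]
Altogether,
\begin{align*}
\sum_p(1-\vol\mathcal A_p)&\leq0.45^7+0.54^{10}+0.543^{10}+2.4\sum_{p\geq7}p^{-4}\\
&<0.0038+0.0022+0.0023+0.0014<0.01 .
\end{align*}
If $n\geq3$, the exponents $7,10,10,-4$ may be replaced by $14,20,20,-6$, and the sum is less than $10^{-4}$. \qed

\subsection{Proof of Theorem \ref{thm:bicubic}}

Let $(n,d)=(2,3)$. Both projections $\pi,\pi':X_F\to\PP^2$ are fibrations in plane cubics, and we use the standard device of moving along them alternately. Call a point $Q$ of a smooth plane cubic \emph{free} if the class of $3Q$ minus a line section is not torsion of order at most $12$. This is an open condition, and it holds at all but finitely many points of each smooth cubic. By Mazur's theorem \cite{Maz}, a cubic over $\Q$ with a free rational point has infinitely many rational points.

Fix $t\in\PP^2(\Q)$ and let $C=\pi^{-1}(t)$. For $F$ outside a proper closed subset of $W$, the following hold.
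\begin{enumerate}
\item The varieties $X_F$ and $C$ are smooth and irreducible.
\item There are two points of $C$ which are free on their fibres under $\pi'$, and the images of these two fibres under $\pi$ are distinct.
\end{enumerate}
For (2), note that one may prescribe $C$, two points on it, and any two cubics through $t$ as the corresponding fibres of $\pi'$.

Suppose that (1) and (2) hold and that $C(\Q)$ is infinite. Let $\Sigma\subset X_F$ be the irreducible surface swept out by the smooth fibres of $\pi'$ which meet $C$. Infinitely many of these fibres have a free rational point, so $\Sigma(\Q)$ is dense in $\Sigma$. By (2), the map $\pi:\Sigma\to\PP^2$ is dominant. Since $\Sigma$ contains $C$, a general point of $\Sigma$ is free on its fibre under $\pi$. Hence a Zariski dense set of fibres of $\pi$ have infinitely many rational points, and $X_F(\Q)$ is Zariski dense.

We apply this to each point of the finite set $\mathcal T$ from Theorem \ref{thm:main}. Finitely many proper closed subsets have density $0$, and $\varepsilon$ is arbitrary. Thus $X_F(\Q)$ is Zariski dense for all admissible $F$ outside a set of density $0$. Theorem \ref{thm:density} completes the proof. \qed

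\end{document}
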